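\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand\cE{\mathcal E}\newcommand\cF{\mathcal F}
\newcommand\cG{\mathcal G}\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}\newcommand\cV{\mathcal V}
\newcommand\cW{\mathcal W}\newcommand\cX{\mathcal X}
\newcommand\bC{\mathbb C}\newcommand\bP{\mathbb P}\newcommand\bQ{\mathbb Q}
\newcommand\drar{\dashrightarrow}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Proj}{Proj}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
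\newtheorem{question}[theorem]{Question}

\title[$K$-trivial varieties with a rational fibration]
{Boundedness of $K$-trivial varieties with a rational fibration of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that irreducible Calabi--Yau and symplectic varieties of a given
dimension are birationally bounded once they have a rational fibration whose
generic fiber has bounded degree. The fibers need not be $K$-trivial: they may be
curves of bounded genus at least two, or varieties of general type of bounded
volume. It follows that a collection of irreducible Calabi--Yau $n$-folds is
birationally bounded if and only if its fibering genus is bounded.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Calabi--Yau varieties are the least understood factors in the
Beauville--Bogomolov decomposition. The basic finiteness problem for them, in its
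birational form, is the following.

\begin{question}\label{quest}
Are irreducible Calabi--Yau varieties of a fixed dimension $n\geq 3$ birationally
bounded?
\end{question}

Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS} give a positive answer for
those fibered in abelian varieties, or in symplectic varieties of a fixed
deformation class. A morphism with $K$-trivial fibers is a special structure: a
variety of Picard rank one has none. On the other hand, every variety has many
\emph{rational} fibrations, such as pencils and linear projections, and their
fibers are usually of general type. We show that these also control the total
space.

A rational fibration $X\drar Y$ has \emph{degree at most $e$} if its generic
fiber, which has positive dimension, is birational over $\bC(Y)$ to a projective
variety of degree at most $e$. See \S~\ref{sec:defs} for the terminology.

\begin{maintheorem}\label{thm:main}
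Fix positive integers $n$ and $e$. The irreducible Calabi--Yau and irreducible
symplectic varieties of dimension $n$ which have a rational fibration of degree
at most $e$ are birationally bounded.
\end{maintheorem}

Nothing is assumed about the base, the indeterminacy locus, the singular fibers,
or the variation of the fibration. For fibers of general type the hypothesis is a
condition on a very general fiber alone.

\begin{corollary}\label{cor:gt}
Fix $n$ and $v>0$. The irreducible Calabi--Yau and irreducible symplectic
varieties of dimension $n$ which have a rational fibration with fibers of general
type and canonical volume at most $v$ are birationally bounded.
\end{corollary}

The \emph{fibering genus} of $X$ is the least genus of the fibers of a rational
fibration of $X$ in curves. It is finite for every $X$.

\begin{corollary}\label{cor:genus}
For a collection of irreducible Calabi--Yau varieties of dimension $n\geq3$, the
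following are equivalent:
\begin{enumerate}
\item it is birationally bounded;
\item the fibering genus of its members is bounded;
\item its members are birational to hypersurfaces $\{P(x_0,\dots,x_n)=0\}$ for
which the degree of $P$ in the two variables $x_0,x_1$ is bounded.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:konno}
Irreducible Calabi--Yau $3$-folds which carry a pencil of surfaces of bounded
geometric genus are birationally bounded.
\end{corollary}

These results fall short of an answer to Question \ref{quest}. They show that it
is equivalent to a bound on the fibering genus, and we do not prove such a bound.

The proof enlarges the fibers one step at a time. Suppose they are of general
type, and let $\Lambda$ be the determinant of a pluricanonical direct image on
$Y$. The triviality of $K_X$ forces $K_Y+t\Lambda$ to be non-pseudoeffective for
a \emph{uniform} $t>0$. So $Y$ is birational to a Mori fiber space $Y_0\to Z$
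with bounded fibers, on which $\Lambda$ has bounded degree. This bounds the
fibers of $X\drar Z$. We then forget $Y$ and repeat the argument over $Z$. The
process stops when the base is a point, or when a polarized $K$-trivial
fibration appears.

\subsection{Previous work}\mbox{}\medskip

{\bf Calabi--Yau varieties.}
Fibering genus one is the case of elliptic fibrations. It is due to Gross
\cite{Gross} in dimension three, to Birkar, Di Cerbo and Svaldi \cite{BDS} when
there is a rational section, and to \cite{EFGMS} in general. Polarized
$K$-trivial fibrations over a bounded base were bounded by Jiao \cite{Jiao} and
by Jiang, Jiao and Zhu \cite{JJZ}; see also \cite{Zhu}. Hu, Liu and Shen
\cite{HLS} bound the bases. Together these give Theorem \ref{thm:main} for fibers
of Kodaira dimension zero, and we use them as the last step of our induction. The
new case is that of fibers of general type.

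Two recent results do not involve a fibration. Xu \cite{Xu} bounds the Betti
numbers of Calabi--Yau manifolds of dimension at most four. Dai and Liu \cite{DL}
prove finiteness of deformation types under a metric non-collapsing hypothesis.
\medskip

{\bf Symplectic varieties.}
The hyperk\"ahler SYZ conjecture was proved by OpenAI \cite{OAI} and by Engel and
Mauri \cite{EM}. With \cite{EFGMS}, it gives finitely many deformation classes of
hyperk\"ahler manifolds with $b_2\geq5$ in each dimension. Their projective
members are still unbounded. Ein and Lazarsfeld \cite{EL} showed that the
fibering genus of a K3 surface of Picard rank one grows like the square root of
its degree, and Voisin \cite{Voisin} studied the invariant for hyperk\"ahler
manifolds. Corollary \ref{cor:gt} is a qualitative analogue of the theorem of Ein
and Lazarsfeld, in every dimension and Picard rank.
\medskip

{\bf Methods.}
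Our positivity estimate comes from Viehweg's fiber product method \cite{Vie}, in
the effective spirit of Esnault and Viehweg \cite{EV}. Towers of Mori fiber
spaces on the base are used for elliptic fibrations in \cite{BDS}. In our setting
the initial fibration cannot be bounded (Ex.~\ref{ex:moving}), so $\Lambda$ is
replaced at each step of the tower.

\subsection{Additional results}
The inductive step holds for every $K$-trivial variety.

\begin{maintheorem}\label{thm:enlarge}
Fix $n$ and $v>0$. There is an integer $e$ with the following property. Let $X$
be a $K$-trivial variety of dimension $n$, and let $X\drar Y$ be a rational
fibration with fibers of general type and volume at most $v$. Then there is a
rational fibration $Y\drar Z$ such that $X\drar Z$ has degree at most $e$.
\end{maintheorem}

Its proof does not use abundance. To finish the proof of Theorem \ref{thm:main}
we also need three results from recent preprints, which are stated in Theorems
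\ref{thm:gmm}, \ref{thm:base} and \ref{thm:jjz}.

\subsection{Outline}
Section \ref{sec:prelim} collects definitions and lemmas on direct images.
Section \ref{sec:gt} proves three uniform estimates for $\Lambda$. They concern
its singularities (Prop.~\ref{prop:decomp}), the slopes it controls
(Prop.~\ref{prop:slope}), and its size relative to $-K_Y$
(Prop.~\ref{prop:negative}). Section \ref{sec:enlarge} combines them to prove
Theorem \ref{thm:enlarge}. Section \ref{sec:notgt} treats fibers which are not of
general type. Section \ref{sec:proofs} completes the proofs and shows that the
hypotheses are needed.

\section{Preliminary material}\label{sec:prelim}

We work over $\bC$. An open set is \emph{big} if its complement has codimension
at least two.

\subsection{\texorpdfstring{$K$}{K}-trivial varieties and rational fibrations}
\label{sec:defs}

As in \cite{EFGMS}, a \emph{$K$-trivial variety} is a normal projective variety
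$X$ with canonical singularities and $K_X\sim0$. It is \emph{irreducible
Calabi--Yau} if no quasi-\'etale cover carries a nonzero reflexive $k$-form with
$0<k<\dim X$. It is \emph{irreducible symplectic} if every quasi-\'etale cover
has no reflexive $1$-forms and, up to scale, a single reflexive $2$-form, which is
symplectic.

\begin{definition}
A $K$-trivial variety $X$ is \emph{indecomposable} if the target of every
dominant rational map $X\drar W$ to a smooth projective variety of smaller
dimension is rationally connected.
\end{definition}

This is a birational property. Irreducible Calabi--Yau and irreducible symplectic
varieties have it. Otherwise $X$ would dominate a non-uniruled variety of
intermediate dimension by \cite{GHS}, and a quasi-\'etale cover of $X$ would split
as a product by \cite[Thm.~14]{KL}.

\begin{definition}
A \emph{rational fibration} is a dominant rational map $X\drar Y$ of projective
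varieties whose generic fiber is geometrically integral of positive dimension. A
\emph{fibration} is one which is a morphism. By \emph{the fibers} of a rational
fibration we mean the very general fibers of a birational model $X'\to Y'$ with
$X'$ and $Y'$ smooth and projective.
\end{definition}

Unlike \cite{EFGMS}, we allow the indeterminacy locus to meet every fiber, and we
allow $Y$ to be a point. If $X$ is $K$-trivial, then $K_{X'}$ is effective, so
the fibers have an effective canonical divisor. A collection of $n$-folds is
\emph{birationally bounded} if its members are birational to projective varieties
of bounded degree. Here, and in the definition of the degree of a rational
fibration, a general projection allows us to use hypersurfaces only.

\begin{lemma}\label{lem:conductor}
Let $T$ be an integral Gorenstein variety and $\rho\colon V\to T$ a resolution.
Then $\rho_*\omega_V^k\subset\omega_T^k$ for all $k\geq1$.
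\end{lemma}

\begin{proof}
Let $\nu\colon T^\nu\to T$ be the normalization and $C$ the conductor divisor. A
section of $\rho_*\omega_V^k$ is a section of
$\nu^*\omega_T^k(-kC)\subset\nu^*\omega_T^k(-C)$, and $\nu_*\cO(-C)$ is an ideal
of $\cO_T$.
\end{proof}

\begin{lemma}\label{lem:degree-volume}
For rational fibrations with fibers of general type and bounded dimension, a bound
on the degree is equivalent to a bound on the volume of the fibers.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:conductor}, a resolution of a hypersurface of dimension $d$ and
degree $e$ has volume at most $e^{d+1}$. Conversely, a pluricanonical map of
bounded order $k$ is birational by \cite[Thm.~1.3]{HMX14}. It is defined over the
function field of the base, and its image has degree at most $k^d$ times the
volume.
\end{proof}

\subsection{Direct images}\label{sec:direct}

A torsion-free sheaf $\cW$ on a smooth projective variety is \emph{weakly
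positive} if for every ample $A$ and every $\alpha>0$ there is $\beta>0$ such
that $(\Sym^{\alpha\beta}\cW)^{\vee\vee}\otimes\cO(\beta A)$ is generically
generated by global sections.

\begin{theorem}\label{thm:positivity}
Let $h\colon V\to Y$ be a fibration of smooth projective varieties.
\begin{enumerate}
\item If $(V,\Delta)$ is log canonical and $k\Delta$ is integral, then
$h_*\cO(k(K_{V/Y}+\Delta))$ is weakly positive \cite{Cam}, \cite[Thm.~1.1]{Fuj17}.
\item If $A$ is very ample on $Y$, then $h_*\omega_V^k\otimes\cO(k(\dim Y+1)A)$ is
globally generated \cite[Thm.~1.4]{PS}.
\end{enumerate}
\end{theorem}

Let $f\colon X'\to Y$ be a fibration of smooth projective varieties, and set
$\cE_k=f_*\omega^k_{X'/Y}$. Let $U\subset Y$ be a big open set over which $f$ is
flat, and let $T$ be the $s$-fold fiber product of $f^{-1}(U)$ over $U$. It is a
local complete intersection, flat over $U$ with integral generic fiber. Hence it
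is integral and Gorenstein.

Choose a fibration $h\colon V\to Y$ with $V$ smooth and projective, which over $U$
is a resolution $\rho$ of $T$. Lemma \ref{lem:conductor}, flat base change and the
projection formula give injections over $U$
\begin{equation}\label{eq:product}
h_*\big(\omega_{V/Y}^k\otimes\rho^*\omega_{T/U}^j\big)\hookrightarrow
(\cE_{k+j}^{\otimes s})^{\vee\vee},\qquad k\geq1,\ j\geq0.
\end{equation}
They are generically isomorphisms, because the general fiber of $T$ is smooth.

\subsection{Counting sections}

\begin{lemma}\label{lem:count}
Let $P$ be a normal projective variety of dimension $p\geq1$, with a very ample
divisor $A$. Let $\cF$ be locally free on an open set $U\subset P^{\rm reg}$, and
let $C\subset U$ be a smooth connected complete intersection of $p-1$ members of
$|A|$. If every invertible subsheaf of $\cF|_C$ has degree at most $b$, where
$b\geq0$, then
\[h^0(U,\cF)\leq \rk(\cF)\,(b+1)^p.\]
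\end{lemma}

\begin{proof}
Filter the sections by their order of vanishing along $C$. The $j$-th graded piece
embeds in $H^0(C,\cF(-jA)|_C)^{\oplus N_j}$, where $N_j$ is the number of monomials
of degree $j$ in $p-1$ variables. This space is zero for $j>b$, and
$\sum_{j\leq b}N_j\leq(b+1)^{p-1}$. A nonzero section of $\cF(-jA)|_C$ vanishes to
order at most $b$ at a given point. Therefore
$h^0(C,\cF(-jA)|_C)\leq\rk(\cF)(b+1)$.
\end{proof}

\section{Fibrations in varieties of general type}\label{sec:gt}

In this section and the next, a \emph{constant} is a positive number depending
only on $n$ and $v$.

\subsection{Stable families}\label{sec:stable}

The canonical models of smooth varieties of general type, of dimension between $1$
and $n$ and volume at most $v$, have finitely many volumes. Indeed, they are
birationally bounded by Lemma \ref{lem:degree-volume}, and plurigenera are
constant in smooth families \cite{Siu}. Let $\cM$ be the moduli stack of stable
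varieties with these dimensions and volumes. It is a proper Deligne--Mumford stack
with projective coarse space $M$ \cite[Thm.~8.1]{Kol}.

Fix a sufficiently large and divisible integer $m$. Every family
$g\colon\cX\to S$ in $\cM$ then has the following properties.
\begin{enumerate}
\item[(S1)] For every positive multiple $k$ of $m$, the sheaf
$\omega_{\cX/S}^{[k]}$ is invertible and relatively very ample. Its direct image is
locally free and commutes with base change. The rank of $g_*\omega^{[m]}_{\cX/S}$
is at most a constant $r_0$.
\item[(S2)] If $S$ is a smooth projective curve, then $K_{\cX/S}$ is nef
\cite{Fuj18}. Its top self-intersection is the degree on $S$ of a fixed ample
$\bQ$-line bundle $\kappa$ on $M$, the CM line bundle \cite{PX}.
\item[(S3)] The line bundles $\det g_*\omega^{[m]}_{\cX/S}$ come from an ample
$\bQ$-line bundle $\lambda$ on $M$.
\item[(S4)] The fibers have at most $q_0$ automorphisms, for a constant $q_0$.
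\end{enumerate}
Property (S3) holds for large $m$ because a positive multiple of $\kappa$ is the
leading coefficient of the Knudsen--Mumford expansion. Fix a constant $a$ such
that $a\lambda-\kappa$ is ample.

Let $F\in\cM$ have canonical singularities, and let $s_1,\dots,s_r$ be a basis of
$H^0(F,mK_F)$. The nonzero section $\det(s_i(x_j))$ defines a Cartier divisor
$\Theta_F\in|mK_{F^r}|$ on the product $F^r$, which has canonical singularities.
The pairs $(F^r,\Theta_F)$ are the fibers of a family of finite type. Taking log
resolutions over a stratification of its base gives:
\begin{enumerate}
\item[(S5)] There is a rational constant $\delta$ such that $(F^r,\delta\Theta_F)$
is klt for every such $F$.
\end{enumerate}

\subsection{The moduli and boundary parts}

\begin{construction}\label{constr}
Let $X\drar Y$ be as in Theorem \ref{thm:enlarge}, with fibers of dimension $d$ and
volume $u\leq v$. Note that $\dim Y>0$, since $X$ is not of general type, and that
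$u\geq m^{-d}$. After a birational modification of $Y$, there are smooth projective
varieties and morphisms
\[X\xleftarrow{\ \pi\ }X'\xrightarrow{\ f\ }Y,\]
with $\pi$ birational and $X'$, $Y$ smooth, such that:
\begin{enumerate}
\item every prime divisor of $X'$ whose image in $Y$ has codimension at least two
is $\pi$-exceptional;
\item there is a reduced snc divisor $\Sigma\subset Y$ such that $f$ is smooth over
$Y^o=Y\setminus\Sigma$, and its relative canonical model there is a family in
$\cM$;
\item the moduli map extends to a morphism $\Phi\colon Y\to M$.
\end{enumerate}
Condition (1) is obtained by flattening \cite[Lem.~7.3]{Vie}. It says that each
prime divisor of $X$ has center of codimension at most one on $Y$, so it persists
under the further blow-ups needed for (2) and (3). Set
\[\cE_k=f_*\omega_{X'/Y}^k,\qquad r=\rk\cE_m,\qquad\Lambda=c_1(\cE_m).\]
We have $2\leq r\leq r_0$.

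The stack $\cM$ has a finite cover by a scheme. So there are a finite Galois cover
$\tau\colon Y_1\to Y$, with $Y_1$ normal, and a family $g\colon\cX\to Y_1$ in $\cM$
which extends the pullback of the family over $Y^o$. Set
$\cG_k=g_*\omega^{[k]}_{\cX/Y_1}$ for $m\mid k$. The sheaves $\cG_k$ and
$\tau^*\cE_k$ agree over $Y^o$.
\end{construction}

\begin{proposition}\label{prop:decomp}
There is a $\bQ$-divisor $B$ on $Y$ such that
\[\Lambda\sim_\bQ\Phi^*\lambda+B,\qquad 0\leq B\leq r_0m\Sigma,\qquad
B_{\rm red}\leq q_0B.\]
For every positive multiple $k$ of $m$, the identification over $Y^o$ extends to a
morphism
\begin{equation}\label{eq:compare}
\tau^*\cE_k\to\cG_k(k\tau^*B_{\rm red}).
\end{equation}
\end{proposition}

\begin{proof}
The target of \eqref{eq:compare} is locally free and $Y_1$ is normal, so we may
work in codimension one. Let $D\subset\Sigma$ be a component, with local parameter
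$t$. Let $Q\subset Y_1$ be a prime divisor over $D$, with local parameter $t_1$ and
ramification index $q$. We localize at the generic points of $D$ and $Q$. Let $X_1$
be a common resolution of $\cX$ and $X'\times_YY_1$.

The pair $(\cX,\cX_Q)$ is log canonical, the fiber $\cX_Q$ is Cartier, and the
generic fiber is canonical. So $\cX$ is canonical, and $\cG_k$ is the direct image
of $\omega^k_{X_1/Y_1}$. We claim that
\begin{equation}\label{eq:sandwich}
\cG_k\subset\tau^*\cE_k\subset t_1^{-k(q-1)}\cG_k.
\end{equation}
The first inclusion is Lemma \ref{lem:conductor} for the integral Gorenstein
variety $X'\times_YY_1$. For the second, a regular $k$-canonical form on $X'$ pulls
back to a regular one on $X_1$, while a generator of $\omega_Y$ pulls back to
$t_1^{q-1}$ times a generator of $\omega_{Y_1}$.

Let $\ell$ be the length of $\tau^*\cE_m/\cG_m$, and define the coefficient of $D$
in $B$ to be $\ell/q$. It does not depend on $Q$, as $\tau$ is Galois. Taking
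determinants gives $\tau^*\Lambda\sim_\bQ\tau^*(\Phi^*\lambda+B)$, and hence the
asserted equivalence on $Y$. By \eqref{eq:sandwich}, $0\leq\ell/q\leq rm$.

The inertia group $I$ at $Q$ is cyclic of order $q$. It acts on $t_1$ modulo
$t_1^2$ by a faithful character $\chi$. By uniqueness of stable limits it acts on
$\cX$, and it acts on $\cX_Q$ through a quotient of order $q'\leq q_0$. Its
character on the fiber of $\det\cG_m$ is $\chi^\ell$. Thus $q$ divides $\ell q'$,
and $\ell/q$ is either zero or at least $1/q_0$. This proves
$B_{\rm red}\leq q_0B$.

When $\ell>0$, the morphism \eqref{eq:compare} exists by \eqref{eq:sandwich}.
Suppose $\ell=0$. Then $\cG_m$ is generated by invariant sections, so $I$ acts
trivially on $H^0(\cX_Q,\omega^{[m]})$. By (S1), it acts trivially on $\cX_Q$.

Let $E_1$ be a component of $\cX_Q$. It has multiplicity one in the fiber, and the
extension $\bC(\cX)/\bC(X')$ has ramification index $q$ along it. So $E_1$ lies
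over a divisor $E$, on some smooth model over $X'$, with ${\rm ord}_E(t)=1$. This
model is smooth over $Y$ at the generic point of $E$, and its base change to $Y_1$
is therefore isomorphic to $\cX$ at the generic point of $E_1$. Sections of $\cE_k$
are regular along $E$, so their pullbacks are regular along $E_1$. This holds for
every $E_1$, and $\cX$ is normal. Hence $\tau^*\cE_k\subset\cG_k$.
\end{proof}

The next statement shows that $\Lambda$ controls all the sheaves $\cE_k$ at once.
The degree of $\Sigma$ plays no role.

\begin{proposition}\label{prop:slope}
There is a constant $c_1$ with the following property. Let $m\mid k$, and let
$C\subset Y$ be a smooth projective curve which meets $Y^o$ and along which $\cE_k$
is locally free. Then every invertible subsheaf of $\cE_k|_C$ has degree at most
$c_1k\,\Lambda\cdot C$.
\end{proposition}

\begin{proof}
Let $C_1$ be the normalization of a component of $\tau^{-1}(C)$ dominating $C$,
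and let $j$ be its degree over $C$. The total space of the stable family
$\cX_1\to C_1$ is integral, of dimension $d+1$. Write $K=K_{\cX_1/C_1}$.

Take an invertible subsheaf of $\cE_k|_C$ of degree $b$. By \eqref{eq:compare}, it
gives a nonzero section of $kK-g^*N$, where $N$ is a divisor on $C_1$ of degree
$j(b-kB_{\rm red}\cdot C)$. Intersect its zero divisor with $K^d$. By (S2),
\[0\leq kK^{d+1}-u\deg N=j\big(k\,\Phi^*\kappa\cdot C-u(b-kB_{\rm red}\cdot C)\big).\]
Since $C\not\subset\Sigma$, it follows that
\[b\leq k\big(q_0\,B\cdot C+am^d\,\Phi^*\lambda\cdot C\big).\]
Both intersection numbers are nonnegative, and their sum is $\Lambda\cdot C$. Take
$c_1=\max\{q_0,am^n\}$.
\end{proof}

\subsection{Negativity on the base}

We now use that $K_X\sim0$. Fix a very ample divisor $H$ on $X$. For a
$\bQ$-divisor $N$ on $Y$, set
\[\deg_H N=f^*N\cdot(\pi^*H)^{n-1}.\]
This is nonnegative when $N$ is pseudoeffective. Since
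$K_{X'}\cdot(\pi^*H)^{n-1}=0$, we have
\[(kK_{X'/Y}+f^*N)\cdot(\pi^*H)^{n-1}=\deg_H(N-kK_Y).\]

Let $N$ be integral. A section of $\cE_k^{\vee\vee}(N)$ is a section of
$kK_{X'/Y}+f^*N$ over the preimage of a big open subset of $Y$. By Construction
\ref{constr}(1), this preimage contains a big open subset of $X^{\rm reg}$ over
which $\pi$ is an isomorphism. Restricting to a general complete intersection curve
of $X$ and applying Lemma \ref{lem:count}, we get
\begin{equation}\label{eq:sections}
h^0(Y,\cE_k^{\vee\vee}(N))\leq
\begin{cases}0&\text{if }b<0,\\(b+1)^n&\text{if }b\geq0,\end{cases}
\qquad b=\deg_H(N-kK_Y).
\end{equation}

\begin{proposition}\label{prop:negative}
There is a constant $c_0$ such that $K_Y+t\Lambda$ is not pseudoeffective for
$0\leq t<c_0$.
\end{proposition}

\begin{proof}
{\bf Step 1.} We show that $\deg_HK_Y<0$.

Let $A$ be very ample on $Y$, and put $N=m(K_Y+(\dim Y+1)A)$. By Theorem
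\ref{thm:positivity}(2) and \eqref{eq:product}, the sheaf
$(\cE_m^{\otimes s})^{\vee\vee}(N)$ is generically generated by global sections for
every $s\geq1$. The image of the multiplication map
$\cE_m^{\otimes s}\to\cE_{sm}$ has rank at least $s+1$, since $r\geq2$ and the
generic fiber of $f$ is geometrically integral. So
$h^0(Y,\cE_{sm}^{\vee\vee}(N))\geq s+1$. If $\deg_HK_Y\geq0$, then
\eqref{eq:sections} bounds this number independently of $s$, a contradiction.
\smallskip

{\bf Step 2.} We show that $\deg_H(K_Y+c\Lambda)\leq0$, where
$c=\delta/(r(1+\delta m))$.

Use the notation $U$, $T$, $V$, $\rho$, $h$ of \S~\ref{sec:direct} with $s=r$.
Shrink $U$ so that $\cE_m$ is locally free on it. The inclusion
$\det\cE_m\subset\cE_m^{\otimes r}$ gives an effective Cartier divisor $\Theta$ on
$T$, linearly equivalent to $mK_{T/U}$ minus the pullback of $\Lambda$.

Let $y\in Y$ be general, and let $F$ be the canonical model of $X'_y$. We may
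choose $V$ so that $\sigma\colon V_y\to F^r$ is a log resolution of
$(F^r,\Theta_F)$. Since $F^r$ is canonical,
$\rho^*\Theta|_{V_y}\geq\sigma^*\Theta_F$. Let $\Delta_y$ be the positive part of
$\delta\sigma^*\Theta_F-K_{V_y/F^r}$. Then:
\begin{itemize}
\item $\Delta_y$ has snc support and, by (S5), coefficients less than one;
\item $\Delta_y\leq\delta\rho^*\Theta|_{V_y}$;
\item $K_{V_y}+\Delta_y-\sigma^*(K_{F^r}+\delta\Theta_F)$ is effective and
exceptional.
\end{itemize}
Make the same construction on the generic fiber, and let $\Delta$ be the closure of
the resulting divisor. After blowing up $V$ away from the generic fiber,
$(V,\Delta)$ is klt. As $\Delta$ is horizontal, $\Delta\leq\delta\rho^*\Theta$ over
$U$.

Take $k$ sufficiently divisible, and put $l=k(1+\delta m)$. The sheaf
$\cW=h_*\cO(k(K_{V/Y}+\Delta))$ is weakly positive by Theorem
\ref{thm:positivity}(1). The inequality $\Delta\leq\delta\rho^*\Theta$ and
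\eqref{eq:product} give an injection
\[\cW\hookrightarrow(\cE_l^{\otimes r})^{\vee\vee}(-k\delta\Lambda).\]
Both sides have rank $h^0(F^r,lK_{F^r})$, so it is generically an isomorphism.
Its composition with multiplication is therefore a \emph{nonzero} map
$\cW\to\cE_{rl}^{\vee\vee}(-k\delta\Lambda)$. The generic fiber of $f$ is integral,
so all the induced maps
\[(\Sym^i\cW)^{\vee\vee}\to\cE_{irl}^{\vee\vee}(-ik\delta\Lambda)\]
are nonzero as well. By weak positivity, for each $\alpha>0$ there is $\beta>0$
such that $\cE_{\alpha\beta rl}^{\vee\vee}(\beta A-\alpha\beta k\delta\Lambda)$ has
a nonzero section. Then \eqref{eq:sections} gives
\[\deg_H(rlK_Y+k\delta\Lambda)\leq\alpha^{-1}\deg_HA.\]
Let $\alpha\to\infty$, and note that $k\delta/(rl)=c$.
\smallskip

By the two steps and linearity, $\deg_H(K_Y+t\Lambda)<0$ for $0\leq t<c$. Take
$c_0=\delta/(r_0(1+\delta m))$.
\end{proof}

\section{Enlarging the fibers}\label{sec:enlarge}

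\begin{proof}[Proof of Theorem \ref{thm:enlarge}]
We use the model of Construction \ref{constr}.
\smallskip

{\bf Step 1.} We construct $Z$.

Fix a rational constant $t<c_0$ with $tr_0m\leq\frac12$. The class $\Phi^*\lambda$
is semiample. By Proposition \ref{prop:decomp} and Bertini's theorem, there is an
effective divisor $\Gamma\sim_\bQ t\Lambda$ with snc support and coefficients at
most $\frac12$. The pair $(Y,\Gamma)$ is $\frac12$-lc, and $K_Y+\Gamma$ is not
pseudoeffective by Proposition \ref{prop:negative}. By \cite{BCHM}, a
$(K_Y+\Gamma)$-MMP ends with a Mori fiber space
\[Y\drar Y_0\to Z,\]
where $Y_0$ is $\bQ$-factorial and $(Y_0,\Gamma_0)$ is $\frac12$-lc.

Let $P$ be a very general fiber of $Y_0\to Z$, of dimension $p\geq1$. The relative
Picard rank is one and $\Gamma_0$ is effective, so $P$ is a $\frac12$-lc Fano
variety. Such varieties are bounded by \cite[Thm.~1.1]{Bir}. So there are constants
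$i_0$ and $c_2$ such that $A_P=-i_0K_P$ is very ample and $A_P^p\leq c_2$.

The linear system $|-i_0K|$ of the generic fiber is defined over $\bC(Z)$. It gives
a rational map from $Y$ to a projective space, and hence one from $X'$. Let
$X''\to X'$ be a smooth model on which this map and the map to $Z$ are morphisms.
Let $A$ be the pullback to $X''$ of a hyperplane, and let $G$ be the fiber of
$X''\to Z$ which corresponds to $P$. Then $G\to P$ is a morphism whose general
fiber is of general type, and $A|_G$ is the pullback of $A_P$.
\smallskip

{\bf Step 2.} We bound $\vol(K_G+A|_G)$.

The map $Y_0\drar Y$ is an open immersion on a big open subset of $Y_0$, since the
MMP extracts no divisor. Fix a multiple $k$ of $m$, and remove from this open set
the locus where $\cE_k$ is not locally free. As $P$ is very general, what remains
meets $P$ in a big open subset $P_k\subset P^{\rm reg}$. We regard $P_k$ as a
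subvariety of $Y$. It meets $Y^o$, and $K_Y|_{P_k}\sim K_{P_k}$.

Let $C$ be a general complete intersection of $p-1$ members of $|A_P|$. It lies in
$P_k$ and meets $Y^o$. Since $(K_Y+\Gamma)\cdot C<0$,
\[t\,\Lambda\cdot C<-K_P\cdot C\leq c_2.\]
Consider the locally free sheaf
\[\cF_k=\cE_k|_{P_k}\otimes\cO(k(K_P+A_P)).\]
By Proposition \ref{prop:slope}, every invertible subsheaf of $\cF_k|_C$ has degree
at most $c_3k$, where $c_3=c_1c_2/t+c_2$.

The sections of $k(K_G+A|_G)$ restrict injectively to sections of $\cF_k$, by
generic base change over $Z$ and the birational invariance of pluricanonical forms.
Lemma \ref{lem:count} gives
\[h^0(G,k(K_G+A|_G))\leq\rk(\cE_k)\,(c_3k+1)^p.\]
Now $\rk\cE_k=uk^d/d!+O(k^{d-1})$ and $\dim G=d+p$. Therefore
\[\vol(K_G+A|_G)\leq\frac{(d+p)!}{d!}\,v\,c_3^{\,p}.\]

{\bf Step 3.} We bound the degree of $X\drar Z$.

The divisor $K_G$ is big over $P$, so $K_G+jA|_G$ is big for $j\gg0$. It is also
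effective, because $X$ is $K$-trivial. Hence
\[K_G+A|_G=\tfrac1j(K_G+jA|_G)+(1-\tfrac1j)K_G\]
is big. A general member of the free system $|A|_G|$ is smooth, and so defines a log
canonical pair with coefficient one. By \cite[Thm.~1.3]{HMX14}, the system
$|m_1(K_G+A|_G)|$ is birational for an integer $m_1$ depending only on $n$. Its
image has degree at most $m_1^{d+p}\vol(K_G+A|_G)$, which is bounded by Step 2.

The divisor $K_{X''}+A$ is defined on $X''$. So the same conclusion holds for the
generic fiber of $X''\to Z$, over the field $\bC(Z)$.
\end{proof}

\section{Fibers which are not of general type}\label{sec:notgt}

\subsection{Results on \texorpdfstring{$K$}{K}-trivial fibrations}

The first theorem is due to OpenAI and to Hu, Ji and Liu. We quote it from
\cite[\S~1]{HLS}.

\begin{theorem}\label{thm:gmm}
A projective log canonical pair over $\bC$ with pseudoeffective log canonical
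divisor has a good minimal model.
\end{theorem}

\begin{theorem}[{\cite[Thm.~1.7(ii)]{HLS}}]\label{thm:base}
Let $V\to W$ be a fibration from a $K$-trivial $n$-fold to a normal variety of
positive dimension, whose resolutions are rationally connected. Then $W$ is
isomorphic in codimension one to a normal projective variety $\widehat W$ with a
very ample divisor whose degree is bounded in terms of $n$.
\end{theorem}

The next statement is the case without boundary of the main theorem of \cite{JJZ}.

\begin{theorem}[Jiang--Jiao--Zhu]\label{thm:jjz}
Fix $n$ and $b>0$. Consider $K$-trivial $n$-folds $V$ with a fibration $V\to W$
over a normal variety, such that
\begin{enumerate}
\item $W$ has a very ample divisor of degree at most $b$, and
\item $V$ has an integral $\bQ$-Cartier divisor which is ample over $W$ and has
volume at most $b$ on the general fiber.
\end{enumerate}
These $V$ are bounded up to isomorphism in codimension one.
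\end{theorem}

We need two standard changes of model.

\begin{lemma}\label{lem:models}
Let $X$ be a $\bQ$-factorial terminal $K$-trivial variety, and let $X\drar W$ be a
rational fibration whose fibers have Kodaira dimension zero. It is birational to a
fibration $V\to\widehat W$, where $V$ is $\bQ$-factorial, terminal, $K$-trivial and
isomorphic to $X$ in codimension one. If $\dim W>0$ and the resolutions of $W$ are
rationally connected, we may take $\widehat W$ as in Theorem \ref{thm:base}.
\end{lemma}

\begin{proof}
Suppose $D$ is a member of a linear system on $X$ without fixed components. For
small $\epsilon>0$, the pair $(X,\epsilon D)$ is klt and has a $\bQ$-factorial good
minimal model $V$ by Theorem \ref{thm:gmm}. No divisor is contracted, since $D$ is
movable. So $V$ is terminal and $K$-trivial, and it has a contraction onto the
$\Proj$ of the section ring of $D$.

Take a smooth model $\pi\colon X'\to X$, $f\colon X'\to W$. Let $D=\pi_*f^*H$, where
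$H$ is a general very ample divisor on $W$. The support of $K_{X'/X}$ contains every
exceptional divisor, so $\pi^*D\leq f^*H+jK_{X'/X}$ for $j\gg0$. The fibers have
Kodaira dimension zero, so ratios of sections of multiples of $D$ are constant on
them. These ratios therefore generate exactly $\bC(W)$. We obtain a fibration
$h\colon V\to W_0$, with $W_0$ birational to $W$.

For the last assertion, apply Theorem \ref{thm:base} to $h$. Let $U$ be a common big
open subset of $W_0$ and $\widehat W$. Let $\widehat H$ be a general member of the
very ample system on $\widehat W$, and let $D$ be the closure in $V$ of the pullback
of $\widehat H|_U$. It is a general member of the moving system which defines
$V\drar\widehat W$. Conversely, a rational function with poles at most $kD$ is
constant on the general fiber of $h$, and descends to a function with poles at most
$k\widehat H$ on $U$. So $D$ and $\widehat H$ have the same section ring. Now apply
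the first paragraph to $V$ and $D$.
\end{proof}

\subsection{Iitaka fibers in a bounded family}

\begin{lemma}\label{lem:iitaka}
Fix $n$ and $e$. There is $b>0$ with the following property. Let $G$ be a smooth
projective variety of dimension at most $n$, with $0\leq\kappa(G)<\dim G$. Suppose
that $G$ has a birational morphism to a hypersurface of degree at most $e$, and that
its Iitaka fibration is a morphism. Let $L$ be the pullback of a hyperplane, and $R$
a very general Iitaka fiber. Then
\[\vol(L|_R+jK_R)\leq b\qquad\text{for all integers }j\geq2.\]
\end{lemma}

\begin{proof}
These volumes do not depend on the smooth model $G$. The integral hypersurfaces in
question are parameterized by a scheme of finite type. By Noetherian induction, it is
enough to find a bound on a dense open subset of any given irreducible locally closed
subvariety $T$ of this scheme.

Shrinking $T$, we get a smooth projective family of resolutions $\cV\to T$. Its
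fibers have the same Kodaira dimension $k$ by \cite{Siu}. We may assume that $k$ is
nonnegative and less than their dimension. After a birational modification and a
further shrinking of $T$, the relative Iitaka fibration is a morphism $\cV\to S$
over $T$. Let $S^o\subset S$ be a smooth dense open set over which $\cV\to S$ is
smooth. We may assume that the fibers $S_t$ are integral of dimension $k$ and meet
$S^o$.

The fibers $R_s$ over $S^o$ have Kodaira dimension zero by \cite{Siu}. A fibration
whose fibers have Kodaira dimension zero, and whose base has dimension
$\kappa(\cV_t)$, is the Iitaka fibration of $\cV_t$. So $\cV_t\to S_t$ is the Iitaka
fibration for every $t\in T$.

For fixed $j$, the number $\vol(L|_{R_s}+jK_{R_s})$ is independent of $s\in S^o$.
To compare two points, choose a general $L'\in|L|$, smooth over an open set
containing both. Then apply the deformation invariance of volume
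\cite[Thm.~1.8]{HMX13} to the pair $(\cV,\frac1jL')$.

It remains to bound these volumes for a single $R=R_s$, independently of $j$. By
Theorem \ref{thm:gmm}, there is a birational contraction $\phi\colon R\drar R_0$ with
$R_0$ $\bQ$-factorial and $K_{R_0}\sim_\bQ0$. Pushing sections forward gives
$\vol(L|_R+jK_R)\leq\vol(\phi_*L|_R)$ for all $j$.
\end{proof}

\begin{proposition}\label{prop:stop}
Fix $n$ and $e$. The indecomposable $K$-trivial $n$-folds which have a rational
fibration of degree at most $e$, with fibers not of general type, are birationally
bounded.
\end{proposition}

\begin{proof}
Let $X\drar Z$ be such a fibration. If $Z$ is a point, there is nothing to prove.
Assume $\dim Z>0$, and replace $X$ by a $\bQ$-factorial terminalization.

The fibers have nonnegative Kodaira dimension, so there is a relative Iitaka
fibration $X\drar W\drar Z$. We have $0<\dim W<n$, and the fibers of $X\drar W$ have
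Kodaira dimension zero. The resolutions of $W$ are rationally connected, because $X$
is indecomposable. Lemma \ref{lem:models} gives a $\bQ$-factorial terminal
$K$-trivial model $V\to\widehat W$ which satisfies Theorem \ref{thm:jjz}(1).

The hypersurface model of the generic fiber of $X\drar Z$ is defined over $\bC(Z)$.
So it is given by a rational map from $V$ to a projective space. Resolve this map by
$\pi\colon V'\to V$, with $V'$ smooth. Let $L$ be the pullback of a general
hyperplane, and put $A=\pi_*L$. This is an effective integral divisor.

Let $\pi_R\colon R\to R_0$ be the induced map of very general fibers over
$\widehat W$. Then $L|_R$ is big, and so is $A|_{R_0}$. As $R_0$ is terminal and
$K$-trivial, $K_R$ is linearly equivalent to an effective divisor whose support
contains every $\pi_R$-exceptional divisor. The difference
$\pi_R^*(A|_{R_0})-L|_R$ is exceptional. Hence, for $j\gg0$,
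\[\vol(A|_{R_0})\leq\vol(L|_R+jK_R)\leq b,\]
with $b$ as in Lemma \ref{lem:iitaka}.

By \cite{BCHM}, for small $\epsilon>0$ the pair $(V,\epsilon A)$ has a log canonical
model over $\widehat W$. It is a birational contraction of $V$, so it is $K$-trivial.
The transform of $A$ is ample over $\widehat W$, and its volume on the general fiber
is unchanged. Theorem \ref{thm:jjz} now applies.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Birational boundedness}

\begin{theorem}[cf.~Theorem \ref{thm:main}]\label{thm:general}
Fix $n$ and $e$. The indecomposable $K$-trivial $n$-folds which have a rational
fibration of degree at most $e$ are birationally bounded.
\end{theorem}

\begin{proof}
We prove the statement for all $e$ at once, by induction on the dimension of the base
of the fibration $X\drar Y$. If $Y$ is a point, then $X$ is birational to a variety
of degree at most $e$. If the fibers are not of general type, apply Proposition
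\ref{prop:stop}.

If the fibers are of general type, their volume is bounded in terms of $n$ and $e$
by Lemma \ref{lem:degree-volume}. Theorem \ref{thm:enlarge} gives a rational
fibration $X\drar Z$ with $\dim Z<\dim Y$, whose degree is bounded in terms of $n$
and $e$. We conclude by induction.
\end{proof}

Theorem \ref{thm:main} is a special case. Corollary \ref{cor:gt} follows from it and
Lemma \ref{lem:degree-volume}.

\begin{proof}[Proof of Corollary \ref{cor:genus}]
Clearly (1) implies (3).

Assume (3), with degree at most $e$ in $x_0,x_1$. The polynomial $P$ involves one of
these two variables, since $X$ is not ruled. So the projection to $(x_2,\dots,x_n)$
is dominant, and its general fibers are plane curves of degree at most $e$. Its Stein
factorization is a rational fibration in curves of genus at most $(e-1)(e-2)/2$. This
gives (2).

Assume (2). Genus zero does not occur, as $X$ is not uniruled. The varieties with
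fibering genus at least two are birationally bounded by Corollary \ref{cor:gt}. In
genus one, apply Lemma \ref{lem:models} to a $\bQ$-factorial terminalization of $X$.
We get a $K$-trivial variety $V$ with a fibration in genus one curves, and a big open
subset of $X^{\rm reg}$ is isomorphic to an open subset of $V$.

Every quasi-\'etale cover of $V$ is thus birational to one of $X$. Spaces of reflexive
forms are birational invariants of projective varieties with canonical singularities
\cite{GKKP}. So $V$ is irreducible Calabi--Yau. By \cite[Thm.~A]{EFGMS}, irreducible
Calabi--Yau $n$-folds fibered in abelian varieties are birationally bounded for
$n\geq3$. This gives (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:konno}]
After a Stein factorization, the pencil is a rational fibration whose fibers $F$ have
bounded $p_g$. If $F$ is of general type, the Bogomolov--Miyaoka--Yau inequality gives
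$\vol(K_F)\leq9(p_g(F)+1)$, and Corollary \ref{cor:gt} applies.

Otherwise, apply Lemma \ref{lem:models} to the relative Iitaka fibration on a
$\bQ$-factorial terminalization. It shows that $X$ is birational to a fibered
Calabi--Yau $3$-fold. These are bounded by \cite[Cor.~1.2]{EFGMS}.
\end{proof}

\subsection{Examples and counterexamples}

\begin{example}
Indecomposability is needed in Theorem \ref{thm:general}. Let $S_0$ be a quartic K3
surface with a pencil of plane sections, and let $S$ be any projective K3 surface.
Then $S\times S_0\drar S\times\bP^1$ has degree at most four. These fourfolds are not
birationally bounded as $S$ varies. Here the induction stops at the $K$-trivial
fibration over $S$, whose base is unbounded.
\end{example}

\begin{example}
The degree has to be measured over the function field of the base. A K3 surface with
Picard lattice $\left(\begin{smallmatrix}0&j\\j&0\end{smallmatrix}\right)$ has a genus
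one fibration, whose geometric generic fiber is a plane cubic. Every polarization has
degree at least $2j$, so these surfaces are unbounded. By Lemma
\ref{lem:degree-volume}, this phenomenon does not occur for fibers of general type.
\end{example}

\begin{example}\label{ex:moving}
Corollary \ref{cor:gt} bounds the variety but not the fibration. Let
$X\subset\bP^1\times\bP^3$ be a smooth hypersurface of bidegree $(2,4)$. Choose a
general map $z\mapsto\ell_z$, of any degree, from $\bP^1$ to the Grassmannian of lines
in $\bP^3$. Projecting the quartic over $z$ from $\ell_z$ gives a rational fibration of
$X$ in curves of genus three. On this single $X$ we obtain families of such fibrations
of arbitrarily large dimension.
\end{example}

\end{document}
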